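# Hard sphere gas with small diameters: a tagged particle over almost polynomial times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We follow one particle in an equilibrium gas of hard spheres of diameter $\varepsilon$, in dimension $d\ge2$ and at Boltzmann–Grad density, while the time of observation grows together with $1/\varepsilon$. We couple its path with the linear Boltzmann process for $\varepsilon^{-c/\log\log(1/\varepsilon)}$ mean free times. The Weak Invariance Principle and the heat equation follow in the same range. As far as we know, earlier results for the interacting gas cover only $o(\log\log(1/\varepsilon))$ mean free times. The proof rests on the hyperbolicity produced by small scatterers.

**Mathematics Subject Classification (2020):** Primary 82C40; Secondary 37C83, 60F17, 82C05.

**Keywords.** Hard spheres, small scatterers, linear Boltzmann equation, limit theorems, shadowing.

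## 1. Introduction

This paper is about the motion of a single particle in a dilute gas of hard spheres at equilibrium. Seen from that particle, the system is a Lorentz gas whose scatterers are small, recoil when they are hit, and collide with each other.

Fix $d\ge2$. Let $\varepsilon>0$ be small, $1\le L\le1/\varepsilon$ and $\mathbb T=\mathbb R^d/L\mathbb Z^d$. A configuration is a finite set $Y\subset\mathbb T\times\mathbb R^d$ of positions and velocities. Let $M$ be the standard Gaussian density on $\mathbb R^d$ and put $\mu=\varepsilon^{1-d}$. The Gibbs measure $\mathbb G$ is the Poisson process of intensity $\mu\,dy\,M(u)\,du$, conditioned on all distances between positions exceeding $\varepsilon$. The mean free path is then of order one.

The tagged particle has state $(x,v)$. Set
$$\lambda=\mathbb G(dY)\,L^{-d}dx\,M(v)\,dv,$$
and let $\mathbb P$ be $\lambda$ conditioned on $|x-y|>\varepsilon$ for all positions $y$ of $Y$. All particles are balls of diameter $\varepsilon$ and equal mass, which move freely and collide elastically. The flow is defined almost everywhere [Al]. It preserves $\mathbb P$, and without the tagged particle it preserves $\mathbb G$. We study the displacement $X_\varepsilon(t)=\int_0^tv(s)\,ds\in\mathbb R^d$ under $\mathbb P$.

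### 1.1 Recalling limit laws as first $\varepsilon\to0$ and then $t\to\infty$ (Boltzmann–Grad limit)

For $\omega\in\mathbb S^{d-1}$ write
$$b(v,u,\omega)=((u-v)\cdot\omega)_+M(u),\qquad V(v,u,\omega)=v+((u-v)\cdot\omega)\,\omega .$$
In the *linear Boltzmann process* the velocity starts with law $M$ and jumps from $v$ to $V(v,u,\omega)$ at rate $b(v,u,\omega)\,du\,d\omega$. Let $X(t)$ be its time integral. The generator $\mathcal L$ of the velocity is self-adjoint on $L^2(M)$ and has a spectral gap (see [BGS]). By the invariance principle for reversible processes [KV],
$$\big(T^{-1/2}X(Tt)\big)_{t\in[0,1]}\Longrightarrow\big(\sqrt{2D}\,B_t\big)_{t\in[0,1]}\quad\text{as }T\to\infty. \tag{1.1}$$
Here $B$ is standard Brownian motion and $D=\frac1d\int v\cdot(-\mathcal L)^{-1}v\,M(v)\,dv>0$.

Building on Lanford's work [La], van Beijeren, Lanford, Lebowitz & Spohn [BLLS] derived the linear Boltzmann equation on every fixed time interval. Bodineau, Gallagher & Saint-Raymond [BGS] made this quantitative. They obtained Brownian motion in a joint limit, provided the number of mean free times is $o(\log\log(1/\varepsilon))$. Fougères [F] improved the rate of convergence, again on doubly logarithmic time scales. The derivation of the nonlinear equation by Deng, Hani & Ma [DHM1, DHM2], surveyed in [BGSS2], has a restriction of the same kind.

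The quantitative proofs expand over collision histories. A history of length $t$ involves about $e^{Ct}$ particles. Summing over histories costs a second exponential, which must be paid for by a power of $\varepsilon$.

### 1.2 Recalling joint limits when the scatterers do not interact

Much longer times are accessible when the scatterers do not collide with each other. Lutsko & Tóth [LT] reach a negative power of the radius for the random Lorentz gas. Matthies & Syntaka [MS] treat an ideal Rayleigh gas. In these models, a region that the particle has not visited carries no information on its past. This is false for hard spheres.

For the planar periodic Lorentz gas there is no such independence either. Bálint, Bruin & Terhesiu [BBT] obtained a joint limit for it by treating the small radius $\rho$ as a source of hyperbolicity. A collision expands by a factor of order at least $1/\rho$. Their growth lemma sums the inverse expansions over all scatterers that can be hit, and their curvature and distortion bounds are explicit in $\rho$. A similar expansion appears in our proof for the interacting gas.

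### 1.3 Main results as $\varepsilon\to0$ and $t\to\infty$ in the joint limit

**Theorem A.** *For every $d\ge2$ there is $c>0$ such that the following holds with*
$$T_\varepsilon=\exp\Big(c\,\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}\Big).$$
*For all small $\varepsilon$ and all $1\le L\le1/\varepsilon$, the processes $X_\varepsilon$ and $X$ can be coupled so that*
$$\sup_{t\le T_\varepsilon}|X_\varepsilon(t)-X(t)|\le T_\varepsilon^{-1}\quad\text{with probability at least }1-T_\varepsilon^{-1}.$$
*In particular, (1.1) holds for $X_\varepsilon$ as $\varepsilon\to0$ and $T\to\infty$ with $T\le T_\varepsilon$.*

Theorem 7.1 is a more precise version, which also matches the individual collisions. Corollary 7.3 gives the heat equation, and Remark 7.4 covers the canonical ensemble.

**Comments on the time scale.** The setting of [BGS] is $N$ spheres on the unit torus with mean free path of order $1/\alpha$. It corresponds to $L=\alpha$ here. The heat equation is derived there for $\alpha=o(\sqrt{\log\log N})$, whereas we allow $\alpha\le N^{c'/\log\log N}$ for some $c'>0$.

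Our range goes far beyond the time $\log(1/\varepsilon)$, after which the collision history of the tagged particle is not expected to resemble a tree. We do not reach a power of $\varepsilon$, and we claim nothing for fixed $\varepsilon$. The double logarithm in the exponent comes from Lemma 3.2.

**Some elements of the proof.** We show that the next collision is almost independent of the whole past, given the present velocity. There are four steps.

1. A kick of size $\varepsilon^{K-1}$ to the tagged particle, for a suitable $K=K(d)$, hardly changes the law of its path. The reason is that a kicked orbit is shadowed by a true one, with small distortion.
2. After $K$ collisions, a random kick of this size has spread the outgoing velocity over a beam much wider than $\varepsilon$.
3. During these collisions the recoil of the partners disturbs few particles. The tagged particle is unlikely to meet any of them.
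4. Averaged over a wide beam, the next collision has nearly the Boltzmann law for most fixed states of the gas.

Steps 1–3 use bounds that resemble the distortion and growth estimates of [BBT]. We do not follow [BBT] in using a spectral gap for the billiard; on the lack of suitable function spaces in higher dimension, see [DL, Problem 8.12].

Several ingredients are borrowed. Convex wave fronts go back to Sinai, see [SC], and the comparison of orbits through their endpoints is in the spirit of [BFK]. The link between shadowing and small noise is classical for smooth systems [Ki]. The use of stationarity to iterate short-time bounds comes from [BLLS, BGS]. Appendix A is a two-copy version of a cluster estimate in [BGSS1], and Lemma 4.1 is a Palm comparison of Chen–Stein type.

Section 2 collects the basic formulas and Section 3 proves two growth lemmas. Section 4 treats a single free flight, and Section 5 shows that the recoil can be ignored. Loss of memory is proved in Section 6 and the limit theorems in Section 7. The appendices contain the estimates on clusters (Appendix A) and on shadowing and distortion (Appendix B).

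## 2. Preliminaries on the hard sphere gas

The collision frequency $\nu(v)=\iint b\,du\,d\omega$ satisfies $0<\nu_0\le\nu(v)\le C(1+|v|)$.

**Notation.** Constants $C$ depend only on $d$, and $\varepsilon$ is always small. The integer $K=K(d)\ge2$ is given by Proposition 6.3, whose proof uses none of the parameters below. We set
$$R=\log(1/\varepsilon),\qquad\Delta=c_0R/\log R,\qquad\beta=e^{-\nu_0\Delta},\qquad\Gamma=\varepsilon^{-1/(8K)},$$
where $c_0=c_0(d)>0$ is chosen in Lemma 3.2. For any fixed $a,C>0$ we have $R^C\le\beta^{-a}$ and $\varepsilon^a\le\beta^C$.

We write $f\lesssim g$ if $f\le R^Cg$, for numbers as well as measures. A quantity is *negligible* if it is $O(\varepsilon^A)$ for every $A$. All bounds are uniform in $L$.

### 2.1 Insertion and flux formulas

For a state $m=(y,u)$, write $m\sim Y$ if $y$ is at distance more than $\varepsilon$ from all positions of $Y$. The definition of $\mathbb G$ gives the Georgii–Nguyen–Zessin equation [NZ]:
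$$\mathbb E_{\mathbb G}\sum_{m\in Y}f(m,Y\setminus\{m\})=\mu\iint\mathbb E_{\mathbb G}\big[1_{m\sim Y}f(m,Y)\big]\,dy\,M(u)\,du. \tag{2.1}$$
Hence the $n$-point correlation functions of $\mathbb G$ are at most $\mu^nM^{\otimes n}$. In particular $\mathbb P\le2\lambda$, and $\mathbb P$ is within $O(\varepsilon)$ of $\lambda$ in total variation.

Let $Y(t)$ be the evolution of $Y$ without the tagged particle. A *line* is a path $\ell(t)=x+tv$; it does not act on the gas. An *entry* of $\ell$ is a triple $(t,u,\omega)$ such that $m=(\ell(t)-\varepsilon\omega,u)\in Y(t)$ and $(u-v)\cdot\omega>0$. By stationarity, (2.1) and $\mu\varepsilon^{d-1}=1$, the flux through the sphere around $\ell(t)$ is
$$\mathbb E_{\mathbb G}\sum_{\text{entries}}f\big(t,u,\omega,Y(t)\setminus\{m\}\big)=\iiint b(v,u,\omega)\,\mathbb E_{\mathbb G}\big[1_{m\sim Y}f(t,u,\omega,Y)\big]\,dt\,du\,d\omega. \tag{2.2}$$
For a sphere of radius $r\le 2\varepsilon$ the same formula holds with an extra factor $(r/\varepsilon)^{d-1}$. So for any time interval $I$,
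$$\mathbb G(\text{some particle comes within }2\varepsilon\text{ of }\ell\text{ during }I)\le C\big(\varepsilon+(1+|v|)|I|\big). \tag{2.3}$$

Let $t_0=0$, let $t_1<t_2<\dots$ be the collision times of the tagged particle, and let $v_n$ be its velocity after $t_n$. We record the $n$-th collision as
$$\xi_n=(Y_n,x_n,v_{n-1},u_n,\omega_n).$$
Here $x_n$ is the position of the tagged particle and $(x_n-\varepsilon\omega_n,u_n)$ is the incoming state of its partner. The configuration $Y_n$ consists of all the *other* particles at time $t_n$.

Define the finite measure $\pi(d\xi)=\lambda(dY,dx,dv)\,b(v,u,\omega)\,du\,d\omega$. The flux formula for $\mathbb P$ gives, for $f\ge0$,
$$\mathbb E\sum_{n\ge1}f(t_n,\xi_n)\le2\int_0^\infty\!\!\int f(t,\xi)\,\pi(d\xi)\,dt. \tag{2.4}$$
In terms of the outgoing velocities $v'=V(v,u,\omega)$ and $u'=u+v-v'$,
$$\pi=\lambda(dY,dx,dv')\,((v'-u')\cdot\omega)_+M(u')\,du'\,d\omega. \tag{2.5}$$

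### 2.2 The transition kernel

Put $c_0^{\,\circ}=(0,v_0)$ and $c_n=(t_n-t_{n-1},v_n)$ for $n\ge1$. For the linear Boltzmann process this sequence is a Markov chain with kernel
$$Pg(v)=\int_0^\infty e^{-\nu(v)s}\iint b(v,u,\omega)\,g\big(s,V(v,u,\omega)\big)\,du\,d\omega\,ds.$$

**Lemma 2.1.** *If $|g|\le1$ and $|v|,|w|\le3R$, then $|Pg(v)-Pg(w)|\lesssim|v-w|$.*

**Proof.** Write $v'=v+r\omega$ with $r>0$, and let $\varphi$ be the standard Gaussian density on $\mathbb R$. The kernel has density $e^{-\nu(v)s}k(v,v')$, where $k(v,v')=r^{2-d}\varphi(v'\cdot\omega)$. At fixed $v'$,
$$|\nabla_vk|\le Cr^{1-d}\big(\varphi(v'\cdot\omega)+|v'|\,|\varphi'(v'\cdot\omega)|\big).$$
Since $v'\cdot\omega=r+v\cdot\omega$, the integral of this over $v'$ is at most $C(1+|v|)$. It remains to use $\nu=\int k\,dv'\ge\nu_0$. $\square$

## 3. Growth lemmas

The first lemma bounds the number of particles affected by a change in the configuration. The second describes the expansion along a prescribed sequence of scatterers.

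### 3.1 The growth lemma in terms of particles

Let $S_1,S_2$ be subsets of a configuration, and let each evolve in isolation for a time $\tau$. Join two points of $S_1\cup S_2$ if the corresponding particles collide in at least one of the two evolutions. The pair is *linked* if this graph is connected. Its *size* is $|S_1\cup S_2|$.

**Lemma 3.1.** *There is $\tau=\tau(d)>0$ such that the $\mathbb G$-expected number of linked pairs of size $n$ is at most $C\mu L^de^{-n}$.*

This is proved in Appendix A. We call $Y$ *calm* if:

- (C1) all speeds in $Y(t)$ are at most $R$ for $|t|\le2\Delta$;
- (C2) every unit ball of $\mathbb R^d$ contains at most $R\mu$ positions of the periodic lift of $Y$;
- (C3) for integers $k$ with $|k\tau|\le2\Delta$, every linked pair in $Y(k\tau)$ has size at most $R^2$, in both directions of time.

The probability that $Y$ is not calm is negligible. For (C1), count the fast particles present at time zero or produced in a collision. By stationarity their expected number is at most $\varepsilon^{-C}e^{-R^2/4}$. For (C2) use the bound on correlation functions, and for (C3) use Lemma 3.1 and stationarity. By (2.1) and translation invariance, for every fixed $y$,
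$$\int\mathbb G\big((y,u)\sim Y,\ Y\cup\{(y,u)\}\text{ is not calm}\big)M(u)\,du\quad\text{is negligible.} \tag{3.1}$$

Given two configurations $Y,Y'$, a particle of either system is *discrepant* at time $t$ if its state lies in the symmetric difference $Y(t)\triangle Y'(t)$.

**Lemma 3.2.** *If $c_0$ is small enough and $Y,Y'$ are calm, then at most $\Gamma\,|Y\triangle Y'|$ particles are discrepant at some time $|t|\le2\Delta$.*

**Proof.** Consider one interval $[k\tau,(k+1)\tau]$ with $k\ge0$, and let $n=|Y(k\tau)\triangle Y'(k\tau)|$. A *cluster* of either system is a connected component of its collision graph on this interval, viewed as a set of states at time $k\tau$. Any union of clusters of one system evolves as it would in isolation. By (C3), a cluster has at most $R^2$ points.

Call a cluster *dirty* if it meets the symmetric difference, and *clean* otherwise. The dirty clusters contain at most $R^2n$ points in total.

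Join two clean clusters if they share a point, and call the resulting components *families*. For a family, let $S_1$ be the union of its $Y$-clusters and $S_2$ the union of its $Y'$-clusters. Both are subsets of $Y(k\tau)$, and they form a linked pair. So a family has at most $R^2$ points.

If a family meets no dirty cluster, then $S_1=S_2$ and its particles move identically in the two systems. Families are disjoint, so at most $R^2n$ of them meet a dirty cluster. Therefore at most $4R^4n$ particles are discrepant during the interval.

Iterate this over at most $2\Delta/\tau+1$ intervals in each direction of time. The total factor is at most $e^{C\Delta\log R}=\varepsilon^{-Cc_0}$, with $C$ independent of $c_0$. We choose $c_0$ so that this is at most $\Gamma$. $\square$

### 3.2 The growth lemma in terms of velocities

Fix $1\le k\le K$, a point $x\in\mathbb R^d$, and lines $y_1,\dots,y_k$ in $\mathbb R^d$ with velocities $|u_i|\le R$. A particle leaves $x$ at time $0$ with velocity $v_0=v$ and hits these moving scatterers in order. This means that at time $t_i$ it is at $y_i(t_i)+\varepsilon\omega_i$, and its velocity changes from $v_{i-1}$ to $v_i=V(v_{i-1},u_i,\omega_i)$. Let $\sigma_i$ be the unit vector along $v_i-u_i'$, where $u_i'=u_i+v_{i-1}-v_i$.

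Let $\mathcal W$ be the set of $v$ for which this happens with
$$\beta\le t_i-t_{i-1}\le\Delta,\qquad|v_{i-1}|\le R,\qquad(u_i-v_{i-1})\cdot\omega_i\ge\beta\qquad(i\le k),$$
$$|(v_i-u_{i+1})\cdot\sigma_i|\ge\beta^2\qquad(i<k).$$
Let $\mathcal W^+$ be the open set obtained by relaxing each bound by a factor $2$ and making it strict. The $t_i$ and $\omega_i$ are smooth functions of $v\in\mathcal W^+$.

**Lemma 3.3.** *(i) The volume of $\mathcal W$ is at most $\beta^{-C}\varepsilon^{(d-1)k}$.*

*(ii) There is $C_1\ge4$ such that the following holds with $\theta=\beta^{C_1}$. For every antisymmetric matrix $A$ with $\|A\|\le\theta$, there is a diffeomorphism $v\mapsto\tilde v$ from a neighbourhood of $\mathcal W$ into $\mathcal W^+$ such that, on $\mathcal W$, its Jacobian is within $\beta^4$ of $1$ and*
$$\tilde\omega_k=e^A\omega_k,\qquad|\tilde v-v|\le\beta^4\varepsilon^k,$$
$$|\tilde t_i-t_i|\le\beta^4\varepsilon\quad(i\le k),\qquad|\tilde v_i-v_i|+|\tilde\omega_i-\omega_i|\le\beta^4\varepsilon\quad(1\le i<k).$$

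**Proof.** The collisions are described by the vanishing of
$$E_0=x+t_1v_0-y_1(t_1)-\varepsilon\omega_1,$$
$$E_i=y_i(t_i)+\varepsilon\omega_i+(t_{i+1}-t_i)v_i-y_{i+1}(t_{i+1})-\varepsilon\omega_{i+1}\qquad(1\le i<k).$$
Here $v_i$ is a polynomial in $v_0,\omega_1,\dots,\omega_i$. On $\mathcal W^+$ the first and second derivatives of $E=(E_i)$ are $\lesssim1$.

We regard $(t_1,\omega_k)$ as parameters, and $U_0=v_0$, $U_i=(\omega_i,t_{i+1})$ as unknowns. Then
$$\partial_UE=\mathbf A+\varepsilon\mathbf B,$$
where $\mathbf A$ is block lower triangular, and $\mathbf B$ has norm at most $1$ and is supported on the first block superdiagonal.

The first diagonal block of $\mathbf A$ is $t_1I$. For the others, put $w=u_i-v_{i-1}$. The map $\omega\mapsto V(v_{i-1},u_i,\omega)$ takes values in the sphere with diameter $[v_{i-1},u_i]$. Its Jacobian is $|w|\,|w\cdot\omega|^{d-2}$, and the normal to that sphere at $v_i$ is $\sigma_i$. So, up to an error $\lesssim\varepsilon$, the determinant of the $i$-th diagonal block has modulus
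$$(t_{i+1}-t_i)^{d-1}\,|w|\,|w\cdot\omega_i|^{d-2}\,|(v_i-u_{i+1})\cdot\sigma_i|\ge\beta^C.$$
Thus $\|\mathbf A^{-1}\|\le\beta^{-C}$ and $|\det\partial_UE|\ge\beta^C$.

We may instead take $v$ as the parameter and $W=(t_i,\omega_i)_{i\le k}$ as unknowns. The matrix $\partial_WE$ is block lower triangular, and
$$|\det\partial_WE|=\varepsilon^{(d-1)k}\prod_{i\le k}(u_i-v_{i-1})\cdot\omega_i .$$
Hence $v\mapsto(t_1,\omega_k)$ is a local diffeomorphism on $\mathcal W^+$, and
$$dv=\frac{|\det\partial_WE|}{|\det\partial_UE|}\,dt_1\,d\omega_k=:\varepsilon^{(d-1)k}J\,dt_1\,d\omega_k,\qquad\beta^C\le J\le\beta^{-C}.$$
The preimages of a point are nondegenerate zeros of a polynomial system of bounded degree, once we add the equations $|\omega_i|^2=1$. By Bézout's theorem there are at most $C$ of them. This proves (i).

The derivative $\partial_{\omega_k}E$ has norm $\varepsilon$ and is supported in the last block. In the series
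$$\partial_{\omega_k}U=-\sum_{j\ge0}(-\varepsilon\mathbf A^{-1}\mathbf B)^j\mathbf A^{-1}\partial_{\omega_k}E,$$
the $j$-th term is supported in the blocks of index at least $k-1-j$. Therefore
$$\|\partial_{\omega_k}U\|\le\beta^{-C}\varepsilon,\qquad\|\partial_{\omega_k}v_0\|\le\beta^{-C}\varepsilon^k,\qquad\|\partial_{\omega_k}\log J\|\le\beta^{-C}. \tag{3.2}$$

Pull back the vector field $(\dot t_1,\dot\omega_k)=(0,A\omega_k)$ to $\mathcal W^+$, and let $v\mapsto\tilde v$ be its time-one map. If $C_1$ is large, (3.2) keeps orbits starting in $\mathcal W$ inside a compact subset of $\mathcal W^+$ up to time one. Rotations preserve $dt_1\,d\omega_k$, so the Jacobian is $J(\tilde v)/J(v)$. All the bounds in (ii) now follow from (3.2). $\square$

## 4. Free flights

For a state $(Y,x,v)$, let $(s,u,\omega)$ be the first entry of the line $x+tv$ at a positive time. In this section $g(s,v')$ is a measurable function with $|g|\le1$ that vanishes for $s>\Delta$. We put
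$$h(Y,x,v)=g\big(s,V(v,u,\omega)\big)-Pg(v), \tag{4.1}$$
where the first term is $0$ if there is no entry.

**Lemma 4.1.** *Let $\varrho=\varepsilon^{1/(4d)}$. With both velocities ranging over the ball of radius $3R$,*
$$\int\big|\mathbb E_{\mathbb G}h(Y,x,v)\big|\,dv\lesssim\varrho,\qquad\iint\big|\mathbb E_{\mathbb G}[h(Y,x,v)h(Y,x,w)]\big|\,dv\,dw\lesssim\varrho .$$

**Proof.** We prove the second bound. The first follows by replacing $h(Y,x,w)$ with $1$. Call the two lines $\ell_v$ and $\ell_w$, and let
$$\psi(t)=\int_t^\Delta e^{-\nu(v)(t'-t)}\iint b\,g(t',V)\,du\,d\omega\,dt'.$$
Then $|\psi|\le1$, $\psi(0)=Pg(v)$, $\psi(\Delta)=0$ and $\psi'(t)=-\iint b\,(g(t,V)-\psi(t))\,du\,d\omega$. Consequently
$$h(Y,x,v)=1_{s\le\Delta}\big(g(s,V)-\psi(s)\big)-\int_0^\Delta1_{s\ge t}\iint b\,\big(g(t,V)-\psi(t)\big)\,du\,d\omega\,dt .$$
Let $\Xi_t$ be the product $1_{s\ge t}\,h(Y,x,w)$, regarded as a function of the configuration at time $t$. With $m=(\ell_v(t)-\varepsilon\omega,u)$, formula (2.2) and stationarity give
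$$\big|\mathbb E_{\mathbb G}[h(Y,x,v)h(Y,x,w)]\big|\le2\int_0^\Delta\!\!\iint b\;\mathbb E_{\mathbb G}\big|1_{m\sim Y}\Xi_t(Y\cup\{m\})-\Xi_t(Y)\big|\,du\,d\omega\,dt. \tag{4.2}$$

Translate so that $m=(0,u)$. The trajectories through $Y$ and $Y\cup\{m\}$ then do not depend on $v$ or $w$, while
$$\ell_v(t')=\varepsilon\omega+(t'-t)v,\qquad\ell_w(t')=\varepsilon\omega-tv+t'w.$$
By (2.3) and (3.1), at a cost $\lesssim\varrho$ we may assume all of the following:

- $t\ge\varrho$, $|u|\le R$ and $m\sim Y$;
- $Y$ and $Y\cup\{m\}$ are calm;
- the particle $m$ has no collision during $[t-\varrho,t]$.

During $[t-\varrho,t)$ the only discrepant particle is then $m$, and it is farther than $\varepsilon$ from $\ell_v$. So the two values of $\Xi_t$ agree, unless a discrepant particle comes within $\varepsilon$ of $\ell_v$ during $[0,t-\varrho]$ or of $\ell_w$ during $[0,\Delta]$.

By Lemma 3.2 there are at most $\Gamma$ such particles, and their speeds are at most $R$. In the exceptional case one of them is within $CR\varepsilon$ of the relevant line at a time $t'\in\varepsilon\mathbb Z$ of the relevant interval. For either line the coefficient of $v$ has modulus at least $\varrho$. So for fixed $w$, each particle and each $t'$ exclude a set of $v$ of volume $\lesssim(\varepsilon/\varrho)^d$, periodic images included. The total is $\lesssim\Gamma\varepsilon^{d-1}\varrho^{-d}\le\varrho$. Integrating (4.2) over $v$ and $w$ completes the proof. $\square$

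The choice $g=1_{s\le\Delta}$ gives
$$\lambda(s>\Delta)\le2\beta. \tag{4.3}$$

Next we average over a beam. Let $O=e^A$, where $A$ is uniformly distributed among the antisymmetric matrices with $\|A\|\le\theta$. For $\xi=(Y,x,v,u,\omega)$ put
$$\bar h(\xi)=\mathbb E_O\,h\big(Y,x,V(v,u,O\omega)\big).$$

**Corollary 4.2.** $\int|\bar h|\,d\pi\le\beta$.

**Proof.** We may restrict to $|v|,|u|\le R$. The law of $O\omega$ has density at most $\theta^{-C}$ on the sphere. Hence, with $V_i=V(v,u,\omega_i)$,
$$\int\bar h^2\,d\pi\lesssim\theta^{-C}\int\big|\mathbb E_{\mathbb G}[h(Y,x,V_1)h(Y,x,V_2)]\big|\,dv\,du\,d\omega_1\,d\omega_2 .$$
Write $u-v=re$ with $|e|=1$. Then $V_1-V_2=rz$, where $z=(e\cdot\omega_1)\omega_1-(e\cdot\omega_2)\omega_2$. The law of $z$ is rotation invariant. Since $|z|\ge\big||e\cdot\omega_1|-|e\cdot\omega_2|\big|$, the event $|z|<z_0$ has measure at most $Cz_0^{1/2}$.

Given $|z|$, and with $r$ distributed as $r^{d-1}dr$, the vector $rz$ has density at most $C|z|^{-d}$. Given $r,e,\omega_1,\omega_2$, the vector $V_1$ is a translate of $v$. By Lemma 4.1 the last integral is therefore $\lesssim z_0^{1/2}+z_0^{-d}\varrho$. For $z_0=\varrho^{1/(2d)}$ this is a positive power of $\varepsilon$, and the Cauchy–Schwarz inequality concludes the proof. $\square$

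## 5. Removing the collision partners

For $0\le j\le K$ we define a dynamics $\mathcal S_j$. It is the hard sphere flow, except that for $i>j$ the $i$-th partner of the tagged particle is deleted as soon as the collision is over. All these dynamics start from the same state, of law $\mathbb P$. The first $K+1$ collisions of $\mathcal S_K$ are the true ones. In $\mathcal S_0$ the gas feels the tagged particle only through the list of deletions.

Call collision $i\le K+1$ *timely* if $t_i\le(K+1)\Delta$ and $|v_0|,\dots,|v_{i-1}|\le R$. In every $\mathcal S_j$,
$$\text{the law of }\xi_i,\text{ restricted to the event that collision }i\text{ is timely, is }\lesssim\pi. \tag{5.1}$$
For $i\le j+1$ this is (2.4). For larger $i$ it follows by induction. Indeed, by (2.5) the restricted law of $(Y_{i-1},x_{i-1},v_{i-1})$ is $\lesssim\lambda$. The next collision is the first entry for this state, so (2.2) applies.

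### 5.1 Good collisions

An initial state is *good* if $Y$ is calm, $|v|\le R$, and $x+tv$ is farther than $2\varepsilon$ from $Y(t)$ for $|t|\le3\beta$.

For a collision $\xi=(Y,x,v,u,\omega)$ write $y=x-\varepsilon\omega$ and $\sigma=(v'-u')/|v'-u'|$. It is *good* if:

- (G1) $Y$ and $Y\cup\{(y,u')\}$ are calm, $|v|,|u|,|v'|\le R$, and $(u-v)\cdot\omega\ge\beta$;
- (G2) the points $x+tv$, $x+tv'$, $y+tu$, $y+tu'$ are farther than $2\varepsilon$ from $Y(t)$ for $|t|\le3\beta$;
- (G3) if the line $x+tv'$ has a first entry in $Y$, with velocity $u^+$, then $|(v'-u^+)\cdot\sigma|\ge\beta|v'-u^+|$.

**Lemma 5.1.** *The initial states that are not good have $\lambda$-measure $\lesssim\beta$. The collisions that are not good have $\pi$-measure $\lesssim\beta$.*

**Proof.** Everything except (G3) follows from (2.3), (3.1) and the form of $\pi$. For (G3) use (2.5). The velocity $u^+$ is determined by $(Y,x,v')$. Given these, (G3) fails only if the direction of $v'-u'$ lies within $C\beta$ of a fixed hyperplane. For $|v'|,|u'|\le R$ this confines $u'$ to a set of volume $\lesssim\beta$. $\square$

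Suppose that the initial state and the first $i$ collisions are good. We shall use two consequences of (G2).

(a) Each of the first $i+1$ flights lasts at least $3\beta$, whether or not the partners are deleted.

(b) Let the gas evolve from time $t_{i-1}$ without the tagged particle. Then the $i$-th partner moves along a line during $[t_i-2\beta,t_i+2\beta]$. Deleting it at any time in this interval leaves the same trajectory $Y_i(\cdot-t_i)$.

### 5.2 Comparison of the dynamics

Let $\mathcal E_j$ be the event that, in $\mathcal S_j$, the initial state and the first $K+1$ collisions are good, and the first $K+1$ flights last at most $\Delta$.

**Proposition 5.2.** *Outside an event of probability $\lesssim\beta$, the event $\mathcal E_0$ holds, and $\mathcal S_0$ has the same $(t_i,u_i,\omega_i)_{i\le K+1}$ as the true dynamics.*

**Proof.** Applying (5.1), (4.3) and Lemma 5.1 to one flight after another gives $\mathbb P(\mathcal E_0^c)\lesssim\beta$. Let $\mathcal B_j$ be the event that $\mathcal S_j$ has a timely collision which is not good. For the same reason, $\mathbb P(\mathcal B_j)\lesssim\beta$.

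Let $\mathcal D_j$ be the part of $\mathcal E_{j-1}\setminus\mathcal B_j$ on which the first $K+1$ collisions of $\mathcal S_{j-1}$ and $\mathcal S_j$ differ. Since $\mathcal E_{j-1}\setminus(\mathcal B_j\cup\mathcal D_j)\subset\mathcal E_j$, it suffices to prove $\mathbb P(\mathcal D_j)\le\beta$ for $1\le j\le K$.

The two dynamics agree up to and including collision $j$. Restart time and the numbering of collisions there. The tagged particle is in a state $(x,v)$. The two gases are $Y$ and $Y'=Y\cup\{p\}$, where $p$ is the outgoing partner, and both are calm. From now on both dynamics delete every partner. By (5.1) and (2.5), it is enough to fix $Y,Y',x$ and show that the velocities $v$ compatible with $\mathcal D_j$ have volume at most $\varepsilon^{1/2}$.

For such a $v$, let $k\le K$ be the index of the first disagreement. Take the earlier of the two $k$-th collisions, or either one if they are simultaneous. It is timely, hence good. Its partner is discrepant at that moment, since otherwise the same collision would occur in both systems.

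To $v$ we attach a list $(r_1,y_1),\dots,(r_k,y_k)$. Here $r_i$ is the element of $\beta\mathbb Z$ in $(t_i-\beta,t_i]$, and $y_i$ is the incoming line of the $i$-th partner, lifted to $\mathbb R^d$. By (a), (G1) and (G3), $v$ belongs to the set $\mathcal W$ of these lines.

We count the lists that occur. By (b), the first $i-1$ terms of a list determine the trajectories of both gases after $i-1$ deletions, with no further reference to $v$. Given these terms:

- There are $\lesssim\beta^{-1}$ choices of $r_i$.
- The line $y_i$ is determined by the state at time $r_i$ of a lifted particle within $CR\Delta$ of $x$. By (C1) and (C2) there are $\lesssim\mu$ choices.
- For $i=k$ that particle is also discrepant at some time in $[r_k,r_k+\beta]$. Both gases are calm after each of the first $k-1$ collisions. So $k$ applications of Lemma 3.2 leave $\lesssim\Gamma^k$ choices.

Summing the bound of Lemma 3.3(i) over the lists gives a volume at most
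$$\sum_{k\le K}\beta^{-C}\mu^{k-1}\Gamma^k\varepsilon^{(d-1)k}\le K\beta^{-C}\Gamma^K\varepsilon^{d-1}\le\varepsilon^{1/2}.\qquad\square$$

## 6. Loss of memory

From now on $g$ is as in Section 4 and is also $\beta^{-1}$-Lipschitz.

### 6.1 A bounded number of collisions

Call a flight of duration $s$ *clear* if no particle comes within $(1+\beta)\varepsilon$ of it during $[0,s-\beta]$, with time counted from its start.

**Lemma 6.1.** *(i) Let $\mathcal R$ be the part of $\mathcal E_0$ on which the first $K+1$ flights of $\mathcal S_0$ are clear. Then $\mathbb P(\mathcal R^c)\lesssim\beta$.*

*(ii) On $\mathcal R$, consider one of these flights, along a line $\ell$ with first entry $(s,u,\omega)$. Let $\tilde\ell$ be a line with $|\tilde\ell(t)-\ell(t)|\le\beta^3\varepsilon$ for $|t|\le2\Delta$, followed in the same gas from some time in $[-\beta,\beta]$. Its first entry is with the same particle, on the same line, and $|\tilde s-s|+|\tilde\omega-\omega|\lesssim\beta^2$.*

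**Proof.** (i) By (5.1) and (2.5) it suffices to treat one flight under $\lambda$. Suppose that $s\le\Delta$, that the flight is not clear, and that no particle starts within $2\varepsilon$ of $x$. Then some particle enters the sphere of radius $(1+\beta)\varepsilon$ before time $\Delta$ and does not reach radius $\varepsilon$ within time $\beta/2$.

This particle has impact parameter at least $\varepsilon$, or relative speed at most $4\varepsilon/\beta$, or a collision within time $\beta/2$. By (2.2) for the larger sphere and by (2.3), the expected number of such entries is $\lesssim\beta$.

(ii) Clearness and goodness exclude all entries before $s-\beta$. They also exclude entries of other particles up to time $s+\beta$. During $[s-\beta,s+\beta]$ the partner moves along a line, and its squared distance from $\ell(s+t)$ is
$$\varepsilon^2-2\varepsilon t\,(u-v)\cdot\omega+t^2|u-v|^2.$$
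Recall that $(u-v)\cdot\omega\ge\beta$ and $|u-v|\le2R$. So the distance exceeds $(1+3\beta^3)\varepsilon$ for $t\le-4\beta^2\varepsilon$, and is less than $(1-3\beta^3)\varepsilon$ for $t=4\beta^2\varepsilon$. Hence $|\tilde s-s|\le4\beta^2\varepsilon$, and then $|\tilde\omega-\omega|\le\beta^3+8R\beta^2$. $\square$

The point of the next result is that $\Psi$ may depend on the gas in an arbitrary way.

**Proposition 6.2.** *Let $1\le k\le K$. Let $\Psi(Y,x,v;c_1,\dots,c_k)$ be measurable, bounded by $1$, $\varepsilon^{-k}$-Lipschitz in $v$, and $\beta^{-1}$-Lipschitz in each $c_i$. Then, for the true dynamics,*
$$\Big|\mathbb E\big[\Psi\cdot\big(g(c_{k+1})-Pg(v_k)\big)\big]\Big|\lesssim\beta .$$

**Proof.** By Proposition 5.2 we may use $\mathcal S_0$ instead. The second factor is then $H=h(Y_k,x_k,v_k)$.

Fix $O=e^A$ with $\|A\|\le\theta$. For $Z=(Y,x,v)\in\mathcal R$, let $y_1,\dots,y_k$ be the lifted lines of the first $k$ partners. Put $\Sigma Z=(Y,x,\tilde v)$, with $\tilde v$ given by Lemma 3.3(ii).

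In passing from $v$ to $\tilde v$, each of the first $k$ flights moves by $\lesssim\beta^4\varepsilon$. Apply Lemma 6.1(ii) and property (b) to one flight after another. They show that the $\mathcal S_0$-orbit of $\Sigma Z$ hits the same $k$ lines and leaves the gas on the same trajectory $Y_k(\cdot-t_k)$.

In particular $\Sigma Z$ determines the lines, so $\Sigma$ is injective on $\mathcal R$. It fixes $(Y,x)$, and it changes $M(v)\,dv$ by a factor $1+O(\beta^3)$. Thus $\Sigma_*(\mathbb P|_{\mathcal R})$ is within $\lesssim\beta$ of $\mathbb P$ in total variation. This gives
$$\big|\mathbb E[\Psi H]-\mathbb E[1_{\mathcal R}\,(\Psi H)\circ\Sigma]\big|\lesssim\beta,\qquad\mathbb P(\mathcal R\setminus\Sigma^{-1}\mathcal R)\lesssim\beta.$$
By Lemma 3.3(ii) and the Lipschitz assumptions, $|\Psi\circ\Sigma-\Psi|\le\beta$ on $\mathcal R$.

The line of flight $k+1$ of $\Sigma Z$ stays within $\beta^3\varepsilon$ of the line
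$$t\mapsto x_k+(t-t_k)\,V(v_{k-1},u_k,O\omega_k)$$
for $|t-t_k|\le3\Delta$. If $\Sigma Z\in\mathcal R$, we can apply Lemma 6.1(ii) to that flight. Together with Lemma 2.1 it yields
$$\big|H(\Sigma Z)-h\big(Y_k,x_k,V(v_{k-1},u_k,O\omega_k)\big)\big|\lesssim\beta.$$
Combining these bounds and averaging over $O$, we find
$$\big|\mathbb E[\Psi H]-\mathbb E[1_{\mathcal R}\,\Psi\,\bar h(\xi_k)]\big|\lesssim\beta.$$
The second expectation is $\lesssim\beta$ by (5.1) and Corollary 4.2. $\square$

### 6.2 The whole past

The past is a function of the present state, but one that is far too irregular for Proposition 6.2. The following result, proved in Appendix B, allows us to smooth it. A *kick* by $a\in\mathbb R^d$ adds $a$ to the velocity of the tagged particle.

**Proposition 6.3.** *There is an integer $K=K(d)\ge2$ with the following property. Let $T=1/\varepsilon$, $\varepsilon\le s\le T/2$ and $|a|\le\varepsilon^{K-1}$. The true orbit and the orbit kicked by $a$ at time $s$, each with initial law $\mathbb P$, can be coupled so that with probability at least $1-\varepsilon$:*

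- *the same pairs collide in the same order, both during $[0,s]$ and during $[s,T]$;*
- *corresponding collision times and corresponding velocities differ by at most $\varepsilon$.*

**Proposition 6.4.** *Let $0\le n\le\beta^{-1}$. Let $F(v_0,c_1,\dots,c_n)$ be bounded by $1$ and $\beta^{-1}$-Lipschitz in each argument. Then*
$$\Big|\mathbb E\big[F\cdot\big(g(c_{n+1})-Pg(v_n)\big)\big]\Big|\lesssim(n+1)\beta^{1/2}.$$

**Proof.** For $n=0$ use Lemma 4.1, and for $1\le n\le K$ use Proposition 6.2. Let $n>K$.

By stationarity and (4.3), a given interval of length $\Delta$ contains no collision of the tagged particle with probability at most $4\beta$. Hence
$$\mathbb P(t_n>n\Delta)\le4n\beta. \tag{6.1}$$
Suppose that a collision with outgoing speeds at most $R$ is followed by another within time $\beta^{1/2}$. Then one of its two outgoing lines meets the rest of the gas within that time. By (2.4) and (2.3), the probability that this happens for a collision in $[0,n\Delta]$ is $\lesssim n\beta^{1/2}$.

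So, outside an event of probability $\lesssim n\beta^{1/2}$, exactly one of the disjoint events
$$\mathcal A_s=\{s-\beta^{1/2}<t_{n-K}\le s<t_{n-K+1}\},\qquad s\in\beta^{1/2}\mathbb N,\quad0<s\le n\Delta+1,$$
occurs. There are $\lesssim n\beta^{-1/2}$ of them. It therefore suffices to prove $|I_s|\lesssim\beta$, where
$$I_s=\mathbb E\big[1_{\mathcal A_s}F\cdot\big(g(c_{n+1})-Pg(v_n)\big)\big].$$

Let $Z=(Y,x,v)$ be the state at time $s$. It has law $\mathbb P$ and determines the past. Let $c'_i(Z)$ describe the collisions after time $s$, with the first flight counted from $s$, and write $c'=(c_1',\dots,c_K')$. Then
$$1_{\mathcal A_s}F=\Phi(Z;c'(Z)),$$
where $\Phi$ uses its first argument only to read off the orbit before time $s$. The function $\Phi$ is bounded by $1$ and is $\beta^{-1}$-Lipschitz in each $c_i'$.

Put $H(Z)=g(c'_{K+1})-Pg(v'_K)$, and write $Z+a$ for the kicked state. For $|a|\le\varepsilon^{K-1}$, Proposition 6.3 gives
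$$\Big|I_s-\mathbb E\big[\Phi\big(Z;c'(Z+a)\big)H(Z+a)\big]\Big|\lesssim\beta. \tag{6.2}$$
To see this, discard an event of probability $\lesssim\beta$. By Proposition 5.2 we may assume that the $K+1$ collisions after $s$ occur before $T$, with speeds at most $R$. By (2.4) we may assume that the tagged particle has no collision within time $\varepsilon$ of $s-\beta^{1/2}$. When the coupling succeeds, the two indicators of $\mathcal A_s$ then agree, and the other factors differ by $\lesssim n\varepsilon/\beta$.

Substitute $Z-a$ for $Z$ in (6.2). This changes $\mathbb P$ by $O(|a|)$ in total variation. Then average over $a$ with a smooth mollifier $\chi$ supported in $|a|\le\varepsilon^{K-1}$. We obtain
$$\big|I_s-\mathbb E[\Psi(Z;c'(Z))H(Z)]\big|\lesssim\beta,\qquad\Psi(Z;c')=\int\chi(a)\,\Phi(Z-a;c')\,da.$$
The Lipschitz constant of $\Psi$ in $v$ is at most $C\varepsilon^{1-K}\le\varepsilon^{-K}$. Proposition 6.2 with $k=K$ completes the proof. $\square$

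## 7. Limit theorems as $\varepsilon\to0$

We now fix the constant in Theorem A by setting $T_\varepsilon=\beta^{-1/(16d+32)}$. Stars mark the quantities of the linear Boltzmann process.

**Theorem 7.1.** *Let $T=T_\varepsilon$. For small $\varepsilon$ there is a coupling in which, with probability at least $1-1/T$,*
$$|v_0-v_0^*|\le T^{-7},\qquad\max_{1\le i\le T^3}|c_i-c_i^*|\le T^{-7},\qquad\sup_{t\le T}|X_\varepsilon(t)-X(t)|\le T^{-1}.$$

**Proof.** Put $\kappa=T^{-8}$ and $n_*=\lceil T^3\rceil$. Let $(\phi_\alpha)_{\alpha\in\kappa\mathbb Z^{1+d}}$ be the partition of unity formed by products of tent functions. Given the orbit, attach independent labels $\alpha_0,\alpha_1,\dots$ to $c_0^{\,\circ},c_1,\dots$, so that a point $c$ receives the label $\alpha$ with probability $\phi_\alpha(c)$. A label is within $C\kappa$ of its point.

Let $v(\alpha)$ be the velocity component of $\alpha$, and define the Markov kernel $p(\alpha,\alpha')=P\phi_{\alpha'}(v(\alpha))$. For $n<n_*$ we bound
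$$e_n=\sum_{\alpha_0,\dots,\alpha_n,\alpha'}\big|\mathbb P(\alpha_0,\dots,\alpha_n,\alpha')-\mathbb P(\alpha_0,\dots,\alpha_n)\,p(\alpha_n,\alpha')\big|.$$

Let $\mathcal I$ be the set of labels whose tents are supported in $[-1,\Delta]\times\{|v|\le R\}$. It has $\lesssim\kappa^{-d-1}$ elements. For any choice of signs, the function
$$F=\sum_{\alpha_0,\dots,\alpha_n}\pm\,\phi_{\alpha_0}(c_0^{\,\circ})\,\phi_{\alpha_1}(c_1)\cdots\phi_{\alpha_n}(c_n)$$
is bounded by $1$ and is $C/\kappa$-Lipschitz in each argument. So Proposition 6.4 applies to $F$ and $g=\phi_{\alpha'}$ for every $\alpha'\in\mathcal I$.

By (6.1) and (2.4), $|v_n|\le R/2$ except with probability $\lesssim(n+1)\beta$. For such $v_n$, Lemma 2.1 allows us to replace $v_n$ by $v(\alpha_n)$ in the kernel at a total cost $\lesssim\kappa$. Moreover, the kernel then gives mass $\lesssim\beta$ to the labels outside $\mathcal I$. Taking complements bounds their true probability by the errors already listed. Altogether,
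$$e_n\lesssim\kappa+n_*\beta^{1/2}\kappa^{-d-1}.$$

By telescoping, the distance in total variation between $(\alpha_0,\dots,\alpha_{n_*})$ and the $p$-chain with the same initial law is at most
$$\sum_{n<n_*}e_n\lesssim T^{-5}+T^{8d+14}\beta^{1/2}\le2T^{-2}.$$
The same bound holds for the labels of the linear Boltzmann process, for which the left side in Proposition 6.4 vanishes. In both cases $v_0$ has law $M$. So the two processes can be coupled to have the same labels up to index $n_*$, except with probability $\lesssim T^{-2}$. This proves the first two bounds.

The Boltzmann process makes $O(T)$ jumps on average in $[0,T+1]$. Hence, except with probability $O(T^{-2})$, we have $t^*_{n_*}>T+1$, and its speed stays below $R$ on that interval.

When the labels agree, $|t_i-t_i^*|\le Cn_*\kappa$ for $i\le n_*$. The two velocities therefore differ by at most $C\kappa$, outside a set of times of length at most $Cn_*^2\kappa$. Integration gives
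$$\sup_{t\le T}|X_\varepsilon(t)-X(t)|\le C\kappa T+CRn_*^2\kappa\le T^{-1}.\qquad\square$$

Together with (1.1), this gives the remaining statement of Theorem A.

**Corollary 7.2.** *Let $\varepsilon\to0$ and $T\to\infty$ with $T\le T_\varepsilon$. Then $T^{-1/2}X_\varepsilon(T\,\cdot)\Longrightarrow\sqrt{2D}\,B$ in $C([0,1],\mathbb R^d)$.*

**Corollary 7.3.** *Let $\rho_0$ be a continuous probability density on $\mathbb R^d/\mathbb Z^d$, and start the system from $\rho_0(x/L)\,\mathbb P$. Let $\varepsilon\to0$ and $L\to\infty$ with $L^2=o(T_\varepsilon)$. Then the density of $x(L^2t)/L$ converges to the solution of $\partial_t\rho=D\nabla^2\rho$ with initial value $\rho_0$. The convergence is uniform in space and on bounded intervals of $t$.*

**Proof.** Under $\mathbb P$ the point $x(0)$ is uniform and independent of $X_\varepsilon$, by translation invariance. So the density in question is $z\mapsto\mathbb E\,\rho_0(z-X_\varepsilon(L^2t)/L)$. Apply Corollary 7.2 and the uniform continuity of $\rho_0$. $\square$

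**Remark 7.4.** The results also hold for the canonical measure $\mathbb G_N$ with $N=\lfloor\mu L^d\rfloor$ untagged particles. Formulas (2.1) and (2.2) then have $\mathbb G_{N-1}$ on the right, with a factor $1+O(\varepsilon)$. The correlation functions are at most $(2\mu)^nM^{\otimes n}$. Thus all upper bounds hold as before, with $\mathbb G_{N-i}$ after $i\le K+1$ removals.

The only cancellation is in (4.2), where the term $\Xi_t(Y)$ is now averaged over $\mathbb G_N$ rather than $\mathbb G_{N-1}$. Up to $O(\varepsilon)$, the former measure arises from the latter by inserting an independent Maxwellian particle at a uniform position. By Lemma 3.2 and translation invariance, the resulting discrepant particles touch the two lines with probability $\lesssim\Gamma\varepsilon^{d-1}$. So Lemma 4.1 is unchanged.

## Appendix A. Estimates on clusters

**Proof of Lemma 3.1.** Label the $n$ particles. Fix their velocities $\mathbf v\in\mathbb R^{dn}$, and one of the $3^n$ ways to cover the labels by $S_1$ and $S_2$. We bound the volume of the set of positions for which the pair is linked.

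Add the edges of the graph in order of time, breaking ties by a fixed rule. Keep only those that join two different components. This produces a tree with edges $(i_k,j_k)$, $1\le k<n$. The $k$-th edge arises in evolution number $r_k\in\{1,2\}$ at a time $s_k$, where $0\le s_1\le\dots\le s_{n-1}\le\tau$.

For a given tree, the change of variables to $y_1$ and the initial differences $z_k=y_{i_k}-y_{j_k}$ preserves Haar measure on $\mathbb T^n$.

Up to time $s_k$, each component formed by the first $k-1$ edges moves as if isolated, in both evolutions. Up to translation, these isolated motions are determined by $\mathbf v$ and $z_1,\dots,z_{k-1}$. Given them, the set of $z_k$ for which $i_k$ and $j_k$ touch at a time in $ds$ has volume at most
$$C\varepsilon^{d-1}\,|v^{r_k}_{i_k}(s)-v^{r_k}_{j_k}(s)|\,ds.$$
By conservation of energy, the sum of this over $(i_k,j_k,r_k)$ is at most $C\varepsilon^{d-1}n^{3/2}|\mathbf v|\,ds$, whatever the earlier data.

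Sum and integrate from the last edge to the first. The volume is at most
$$L^d\,\frac{(C\varepsilon^{d-1}n^{3/2}|\mathbf v|\,\tau)^{n-1}}{(n-1)!}.$$
The Gaussian mean of $|\mathbf v|^{n-1}$ is at most $(Cn)^{(n-1)/2}$. By the bound on correlation functions, the expected number of linked pairs of size $n$ is at most
$$3^n\mu L^d\,\frac{(C\tau n^2)^{n-1}}{n!\,(n-1)!}\le3\mu L^d(C'\tau)^{n-1}.$$
Choose $\tau=1/(eC')$. $\square$

## Appendix B. Shadowing and distortion properties

**Proof of Proposition 6.3.** Let $N$ be the total number of particles, and write $(q,p)\in\mathbb T^N\times\mathbb R^{dN}$ for the full state. Except with negligible probability, $N\le\varepsilon^{-2d}$ and $|p|\le\varepsilon^{-2d}$. Below, $\Lambda$ denotes a bound of the form $\varepsilon^{-C}$. The exponent may change from line to line, but never depends on $K$.

The flow is a billiard with walls $f_\alpha=0$, where $f_\alpha(q)=(|q_i-q_j|-\varepsilon)/\sqrt2$ for $\alpha=\{i,j\}$. Near its wall, $f_\alpha$ is convex, $|\nabla f_\alpha|=1$, and its derivatives up to order three are at most $\Lambda$.

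**Regular orbits.** A state is *$\rho$-singular* in either of two cases:

- $f_\alpha\le\rho$ for two different pairs $\alpha$;
- $f_\alpha\le\rho$ and $|p\cdot\nabla f_\alpha|\le\rho$ for some $\alpha$.

The bound on correlation functions shows that such states have probability at most $\Lambda\rho^2$. An orbit on $[0,T]$ is *$\rho$-regular* if it contains no $\rho$-singular state, and all $f_\alpha$ exceed $\rho$ at the times $0,s,T$.

If a true orbit is $\rho$-singular at some time, then it is $\Lambda\rho$-singular at the nearest time in $\rho\mathbb Z$. Indeed, positions change by at most $\Lambda\rho$ in between. The same holds for $|p\cdot\nabla f_\alpha|$ unless another pair collides, and such a collision puts us in the first case.

By stationarity, irregular orbits have probability at most $\Lambda\rho$. Fix $\rho$, a power of $\varepsilon$, so that this is at most $\varepsilon^2$. From now on $\Lambda$ may depend on this power.

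The *events* of an orbit are its collisions and the times $0,s,T$. On a $\rho/2$-regular orbit, kicked or not, consecutive events are at least $1/\Lambda$ apart. (A pair can collide twice in a row only by travelling around the torus.) So there are at most $\Lambda$ events.

**Variations.** Along a flight a variation satisfies $(\delta q)'=\delta p$ and $(\delta p)'=0$. At a collision with normal $\mathbf n=\nabla f_\alpha$, put $S=I-2\mathbf n\mathbf n^{\mathsf T}$. Differentiating $p^+=Sp^-$ gives
$$\delta q^+=S\,\delta q^-,\qquad\delta p^+=S\,\delta p^-+\Theta\,\delta q^+,$$
where
$$\Theta=2(\mathbf n\cdot p^+)\,Q^{\mathsf T}(\nabla^2f_\alpha)\,Q\ge0,\qquad Q=I-\frac{p^+\mathbf n^{\mathsf T}}{\mathbf n\cdot p^+}.$$
Here $\nabla^2f_\alpha$ is the Hessian. The collision time varies by $-\mathbf n\cdot\delta q^+/(\mathbf n\cdot p^+)$.

Fix $q(0)$ and the kick, and let $G(t)=\partial q(t)/\partial p(0)$. The corresponding variations satisfy $\delta p=\Omega\,\delta q$, where $\Omega(t)=t^{-1}I$ on the first flight. Afterwards,
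$$\Omega\mapsto\Omega(I+\sigma\Omega)^{-1}\ \text{ over a flight of duration }\sigma,\qquad\Omega\mapsto S\Omega S+\Theta\ \text{ at a collision.} \tag{B.1}$$
So $\Omega$ is symmetric and positive definite. Its norm is at most $1/\sigma$ at the end of a flight, and hence at most $\Lambda$ on both sides of every event after time $0$.

Let $\sigma_0,\sigma_1,\dots$ be the gaps between events, and let $\Omega_m$ be the value of $\Omega$ just after event $m$. Then
$$|\det G(T)|=\sigma_0^{dN}\prod_{m\ge1}\det(I+\sigma_m\Omega_m)>0. \tag{B.2}$$

**Shadowing.** Apply the kick $ra$ for $r\in[0,1]$, and adjust $p(0)$ so that $q(0)$ and $q(T)$ remain fixed:
$$\frac{dp(0)}{dr}=-G(T)^{-1}\partial_rq(T). \tag{B.3}$$
This is a smooth differential equation on the open set of $(p(0),r)$ for which the orbit is $\rho/2$-regular and $|p(0)|<2\varepsilon^{-2d}$. We start it at $r=0$ from a $\rho$-regular orbit.

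Let $(\delta q,\delta p)$ now be the derivative of the orbit along the solution, and put $\zeta=\delta p-\Omega\,\delta q$. This vector vanishes before time $s$ and has norm $|a|$ just after it. It satisfies $\zeta'=-\Omega\zeta$ along flights and $\zeta^+=S\zeta^-$ at collisions. Hence $|\zeta|\le|a|$ throughout.

Since $(\delta q)'=\Omega\,\delta q+\zeta$ with $\Omega\ge0$, we have $|\delta q|'\ge-|a|$. Collisions preserve $|\delta q|$, and $\delta q(T)=0$. Therefore
$$|\delta q(t)|\le T|a|\qquad\text{for all }t\in[0,T].$$
Evaluating $\delta p=\Omega\,\delta q+\zeta$ at the end of each flight gives $|\delta p|\le\Lambda|a|$. So all collision times, collision points and velocities have $r$-derivatives at most $\Lambda|a|$. The same holds for the matrices $S$ and $\Theta$.

If $K$ is large, the orbit therefore stays $2\rho/3$-regular as long as the solution exists. A limit of such orbits is again a $\rho/2$-regular orbit. In particular it cannot touch a wall inside a flight, since the state at that point would be singular. So the solution extends to $r=1$ with an unchanged sequence of events.

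This defines a map $\mathcal H$ from regular initial states of true orbits to initial states of kicked orbits. It is injective by uniqueness for (B.3). It moves collision times and velocities by at most $\Lambda|a|$.

**Distortion.** Let a dot denote the derivative along (B.3). If $\widehat\Omega=\Omega(I+\sigma\Omega)^{-1}$, then
$$\dot{\widehat\Omega}=(I+\sigma\Omega)^{-1}\dot\Omega\,(I+\sigma\Omega)^{-1}-\dot\sigma\,\widehat\Omega^2.$$
We have $\|(I+\sigma\Omega)^{-1}\|\le1$, and $S$ is orthogonal. So each operation in (B.1) *adds* at most $\Lambda|a|$ to $\|\dot\Omega\|$, with no multiplicative growth. There are at most $\Lambda$ operations, so $\|\dot\Omega_m\|\le\Lambda|a|$ for all $m\ge1$. By (B.2),
$$\Big|\frac d{dr}\log|\det G(T)|\Big|\le\Lambda|a|.$$

The map $\mathcal H$ preserves $q(0)$ and $q(T)$. Its Jacobian is thus the ratio of the values of $|\det G(T)|$ at $r=0$ and $r=1$, which is $1+O(\Lambda|a|)$. The Gibbs density $e^{-|p|^2/2}$ also changes by a factor $1+O(\Lambda|a|)$.

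Finally, choose $K$ so that $\Lambda\varepsilon^{K-1}\le\varepsilon^2\rho$ for each of the finitely many bounds $\Lambda$ above. Then $\mathcal H$ carries the restriction of $\mathbb P$ to regular orbits to a measure within $O(\varepsilon^2)$ of $\mathbb P$ in total variation. This gives the required coupling. $\square$

## References

[Al] R. K. Alexander, *The infinite hard sphere system*, Ph.D. thesis, University of California, Berkeley, 1975.

[BBT] P. Bálint, H. Bruin, D. Terhesiu, *Periodic Lorentz gas with small scatterers*, Probab. Theory Related Fields 186 (2023); arXiv:2107.10529.

[BLLS] H. van Beijeren, O. E. Lanford, J. L. Lebowitz, H. Spohn, *Equilibrium time correlation functions in the low-density limit*, J. Stat. Phys. 22 (1980).

[BGS] T. Bodineau, I. Gallagher, L. Saint-Raymond, *The Brownian motion as the limit of a deterministic system of hard-spheres*, Invent. Math. 203 (2016).

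[BGSS1] T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, *Cluster expansion for a dilute hard sphere gas dynamics*, J. Math. Phys. 63 (2022).

[BGSS2] T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, *Derivation of the Boltzmann equation from hard-sphere dynamics (after Y. Deng, Z. Hani, and X. Ma)*, arXiv:2602.04407.

[BFK] D. Burago, S. Ferleger, A. Kononenko, *Uniform estimates on the number of collisions in semi-dispersing billiards*, Ann. of Math. 147 (1998).

[DL] M. F. Demers, C. Liverani, *Recent progress in the application of transfer operators to dispersing billiards*, arXiv:2606.10155.

[DHM1] Y. Deng, Z. Hani, X. Ma, *Long time derivation of the Boltzmann equation from hard sphere dynamics*, arXiv:2408.07818.

[DHM2] Y. Deng, Z. Hani, X. Ma, *Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory*, arXiv:2503.01800.

[F] F. Fougères, *On the derivation of the linear Boltzmann equation from the nonideal Rayleigh gas*, J. Stat. Phys. 191 (2024).

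[Ki] Yu. Kifer, *Random Perturbations of Dynamical Systems*, Birkhäuser, 1988.

[KV] C. Kipnis, S. R. S. Varadhan, *Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions*, Comm. Math. Phys. 104 (1986).

[La] O. E. Lanford, *Time evolution of large classical systems*, Lecture Notes in Physics 38, Springer, 1975.

[LT] C. Lutsko, B. Tóth, *Invariance principle for the random Lorentz gas – beyond the Boltzmann–Grad limit*, Comm. Math. Phys. 379 (2020).

[MS] K. Matthies, T. Syntaka, *Derivation of kinetic and diffusion equations from a hard-sphere Rayleigh gas using collision trees and semigroups*, preprint, 2024.

[NZ] X. X. Nguyen, H. Zessin, *Integral and differential characterizations of the Gibbs process*, Math. Nachr. 88 (1979).

[SC] Ya. G. Sinai, N. I. Chernov, *Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls*, Russian Math. Surveys 42 (1987).
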